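\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\F}{\mathbf F}
\newcommand{\HH}{\mathbf H}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Li}{{\bf L}{\rm i}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\sep}{\begin{center}$\star$\end{center}}

\title[Where Abel's relation ends]{Where Abel's relation ends:\\ hyperlogarithmic identities\\ on webs of rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Castravet and Pirio attached to each del Pezzo surface of degree $7-w$, for $1\le w\le 6$, a functional identity between antisymmetric hyperlogarithms of weight $w$. The first two are the identities of Cauchy and Abel. We prove that this series cannot be continued on any planar web of rational curves: such a web carries no antisymmetric identity of weight $w\geq 7$. In weights $1,2,4,5,6$, every antisymmetric identity it carries is a linear combination of del Pezzo identities. The same holds in weight $3$ under a condition on singular fibres. With no symmetry assumption, we show that every identity of weight $w\geq 23$ is an identity between polynomials in logarithms. In particular, the polylogarithms of large weight satisfy no functional equation on a web of rational curves.
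\end{abstract}

\maketitle

This text takes up the question that motivates \cite{CP} and \cite{P}. We work over $\C$, and surfaces are smooth and projective. All functional identities have finitely many terms. For real vectors, $\theta\cdot\theta'$ and $|\theta|$ denote the Euclidean scalar product and norm.

\section{\bf Introduction}

The logarithm satisfies Cauchy's identity
$$\Log(x)-\Log(y)-\Log(x/y)=0,$$
and Rogers' dilogarithm, suitably normalized, satisfies Abel's identity
$$
\mathsf R(x)-\mathsf R(y)-\mathsf R\Big(\frac xy\Big)-\mathsf R\Big(\frac{1-y}{1-x}\Big)+\mathsf R\Big(\frac{x(1-y)}{y(1-x)}\Big)=0 .
$$
It is an old expectation that these are the beginning of an infinite series, with one identity in each weight (see \cite{HM} and \cite[\S1.1]{CP}). Griffiths asked in \cite[\S4.1]{Gr} whether each polylogarithm $\Li_w$ has a functional equation which is an abelian relation of a web of maximal rank. Equations in two variables were found by Kummer up to weight $5$ (see \cite{Le}) and by Gangl in weights $6$ and $7$ (see \cite{Ga}), but they follow no known pattern.

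A uniform series does exist for hyperlogarithms. A conic fibration $\phi_\cc$ on a del Pezzo surface of degree $7-w$ has $w+1$ singular values $p_0,\dots,p_w$, which we may take to be finite. Let $AH^w_\cc(\phi_\cc)$ be the iterated integral of the antisymmetric tensor
$$
\Theta_\cc=\bigwedge_{j=1}^w d\Log\frac{\phi_\cc-p_j}{\phi_\cc-p_0}.
$$

\begin{thm*}[{\cite[Theorem 1.1 and \S2.1]{CP}}]
Let $Y$ be a del Pezzo surface of degree $7-w$, with $1\le w\le6$. For suitable signs one has $\sum_\cc\pm\Theta_\cc=0$, the sum being over all conic fibrations of $Y$. Equivalently,
\begin{equation*}
\sum_\cc \pm\, AH^w_\cc(\phi_\cc)=0 . \tag{${\bf HLog}_Y$}
\end{equation*}
\end{thm*}

For $w=1,2$ these are the identities of Cauchy and Abel. Pirio \cite{P} derives those of weight $2\le w\le5$ from the Gelfand--MacPherson webs of types $A_4,D_5,E_6,E_7$, and discusses in what sense they are the natural generalizations of Abel's relation. Two questions remain. The construction stops at $w=6$, because there are no more del Pezzo surfaces. Can other webs continue it? And are there other identities of this kind in weight at most $6$?

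\sep

We study these questions for \emph{webs of rational curves}. Such a web is given by non-constant functions $U_1,\dots,U_N\in\C(x,y)$, with $dU_i\wedge dU_j\neq0$ for $i\ne j$, such that the components of a general level curve of each $U_i$ are rational. There is no condition on $N$, on the degrees, or on the position of the base points.

The del Pezzo webs are of this type. So are the webs of the Spence--Kummer equation of $\Li_3$ and of Kummer's equations of $\Li_4$ and $\Li_5$.

A \emph{ruling} of a rational surface $X$ is a morphism $X\to\PP^1$ whose general fibre is a smooth rational curve, taken up to automorphisms of $\PP^1$. After blowing up the base points and taking Stein factorizations, a web of rational curves becomes a finite set of rulings of some $X$. A \emph{relation of weight $w$ on $X$} is an identity $\sum L_i(\phi_i)=0$, where the $\phi_i$ are distinct rulings and the $L_i$ are hyperlogarithms of weight $w$. It is \emph{antisymmetric} if their symbols are. Precise definitions are in \S\ref{SS:symbols}.

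\begin{thm}\label{T:A}
Let $X$ be a rational surface.
\begin{enumerate}
\item[1.] For $w\geq7$, there is no non-zero antisymmetric relation of weight $w$ on $X$.
\item[2.] For $w\in\{1,2,4,5,6\}$, the antisymmetric relations of weight $w$ on $X$ are spanned by the pull-backs $g^*{\bf HLog}_Y$, where $g:X\to Y$ runs through the birational morphisms onto del Pezzo surfaces of degree $7-w$.
\item[3.] The same holds for $w=3$ if each ruling of $X$ has at most two fibres with more than two components.
\end{enumerate}
\end{thm}

Thus the identity with $2160$ terms attached to $E_8$ is the last of its kind, and it generates all the antisymmetric relations of its weight. The condition in the third point holds whenever $X$ has no smooth rational curve of self-intersection $\le-2$. This covers the blow-up of $\PP^2$ at any number of very general points.

Without antisymmetry there are elementary relations in every weight, such as
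$$\sum_{k=0}^{w+1}(-1)^k\binom{w+1}{k}\Log^w(x^ky)=0 .$$
In large weight there is nothing else, and the threshold does not depend on the web.

\begin{thm}\label{T:B}
Let $\sum L_i(\phi_i)=0$ be a relation of weight $w$ on a rational surface.
\begin{enumerate}
\item[1.] If $w\geq23$, the symbol of each $L_i$ is symmetric. In other words, each $L_i$ is a polynomial in logarithms.
\item[2.] If $w\geq7$ and all fibres of the $\phi_i$ have at most two components, then each $L_i$ is zero.
\end{enumerate}
\end{thm}

\begin{cor}\label{C:Li}
Let $U_1,\dots,U_N$ define a web of rational curves, let $c_1,\dots,c_N\in\C$ and let $w\geq23$. Assume that $\sum c_i\,\Li_w(U_i)$ is locally equal to a polynomial, with constant coefficients, in hyperlogarithms of weight less than $w$ evaluated at rational functions. Then all the $c_i$ vanish.
\end{cor}

So Griffiths' question has a negative answer for webs of rational curves, even if the condition on the rank is dropped. We do not settle it for webs with leaves of positive genus, and we do not expect the number $23$ to be optimal.

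\sep

The closest earlier impossibility theorem we know is Wechsung's \cite{We}. It excludes, beyond weight $5$, equations whose arguments have the special product form used by Kummer. In weight $2$, de Jeu \cite{dJ} proved that Abel's identity generates the dilogarithmic identities with arbitrary rational arguments; Theorem \ref{T:A} is a counterpart in higher weight. Fazoli and Pereira \cite{FP} recently showed that the abelian relations of webs on projective manifolds are Liouvillian. Their statement does not bound the number of integrations independently of the web.

Our method adapts the Noether--Fano inequality of the theory of Cremona transformations (see \cite{Co}). Del Pezzo surfaces play a similar role for the relations in the Sarkisov program \cite{Ka,LZ}. We consider the ruling of largest degree in a relation. Taking residues shows that prescribed components of its fibres are also contracted by a ruling of smaller degree. In the antisymmetric case this produces a del Pezzo surface, whose identity can be subtracted to lower the degree. In large weight it is impossible.

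Section \ref{S:Prelim} sets up the residues and the inequality. Theorem \ref{T:A} is proved in Section \ref{S:A}. Theorem \ref{T:B} and its corollary are proved in Section \ref{S:B}. The last section lists the cases left open.

\section{\bf Preliminaries: hyperlogarithms and the geometry of rulings}\label{S:Prelim}

We fix a rational surface $X$, with canonical class $K$. A ruling $\phi_\cc$ is determined by the class $\cc$ of its fibres, and we also call $\cc$ a ruling. One has $\cc^2=0$ and $K\cdot\cc=-2$. Distinct rulings satisfy $\cc\cdot\cc'\geq1$.

\subsection{\bf Symbols and residues}\label{SS:symbols}
Let $\HH$ be the complex vector space spanned by the forms $df/f$, with $f\in\C(X)^*$. Let $\HH_\cc\subset\HH$ be the pull-back under $\phi_\cc$ of the space of rational $1$-forms on $\PP^1$ with simple poles. We fix a general base point. A hyperlogarithm of weight $w$ in $\phi_\cc$ is the iterated integral of a tensor $\omega_\cc\in\HH_\cc^{\otimes w}$, called its symbol.

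Homotopy invariant iterated integrals of forms in $\HH$ are determined by their symbols, and products correspond to shuffle products (see \cite{Ch} and \cite[\S2.1]{CP}). Hence an identity between hyperlogarithms splits according to the weight. A relation of weight $w$ is the same thing as a finitely supported family
$$
\omega=(\omega_\cc)_\cc,\qquad \omega_\cc\in\HH_\cc^{\otimes w},\qquad \sum_\cc\omega_\cc=0\ \text{ in }\HH^{\otimes w}.
$$
The group $\mathfrak S_w$ acts on relations by permuting the factors. A relation is antisymmetric if $\omega_\cc\in\wedge^w\HH_\cc$ for all $\cc$.

For $p_1,\dots,p_w\in\PP^1$, let $\omega_\cc(p_1,\dots,p_w)$ be the number obtained by taking the residue at $p_j$ in the $j$-th factor, for every $j$. This function has finite support and determines $\omega_\cc$. By the residue theorem, its sum over any one of its variables is zero.

\begin{lem}\label{L:res}
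Let $\omega$ be a relation with $\omega_\cc(p_1,\dots,p_w)\neq0$. For each $j$, choose an irreducible component $v_j$ of $\phi_\cc^{-1}(p_j)$. Then there is a ruling $\cc'\neq\cc$ with $\omega_{\cc'}\ne0$ such that $\cc'\cdot v_j=0$ for all $j$. If $\omega$ is antisymmetric, one can choose $\cc'$ so that the $v_j$ lie in pairwise distinct fibres of $\phi_{\cc'}$.
\end{lem}

\begin{proof}
The residue of a form $\phi^*\eta$ along a curve $v$ vanishes if $\phi$ is not constant on $v$. It equals $b\operatorname{Res}_p\eta$ if $v$ has multiplicity $b$ in the fibre over $p$. So the linear form $\operatorname{Res}_{v_1}\otimes\dots\otimes\operatorname{Res}_{v_w}$ does not vanish on $\omega_\cc$. It must then be non-zero on another term $\omega_{\cc'}$. This means that $\phi_{\cc'}$ maps each $v_j$ to a point $p_j'$ and that $\omega_{\cc'}(p'_1,\dots,p_w')\neq0$. In the antisymmetric case the $p'_j$ are therefore distinct.
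\end{proof}

Since $\cc\cdot\cc'>0$, the curves $v_j$ never include all the components of a fibre of $\phi_\cc$. In particular, the fibres over the $p_j$ are singular.

\subsection{\bf A model adapted to a ruling}\label{SS:model}
We fix an ample real class $H$ such that $H\cdot D\neq0$ for every non-zero $D\in{\rm Pic}(X)$. We write $\cc'<\cc$ when $H\cdot\cc'<H\cdot\cc$. This is a total order on rulings. Each ruling has finitely many predecessors, because nef classes of bounded degree form a compact set. The \emph{leading ruling} of a non-zero relation is the largest $\cc$ with $\omega_\cc\neq0$.

Let $\cc$ be a ruling with at least one singular fibre, and set $d=H\cdot\cc$. As $K\cdot\cc=-2$, the $(-1)$-curves of a singular fibre have total multiplicity at least $2$. One of them thus has degree at most $d/2$. We contract it and repeat, measuring degrees after pulling back to $X$. We end with a birational morphism over $\PP^1$ onto a Hirzebruch surface,
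$$\pi:X\longrightarrow\F_n .$$
It is the blow-up of points $q_i$, for $i\in I$, some of which may be infinitely near. Let $E_i$ be the total transform in $X$ of the exceptional curve of $q_i$. We set
$$
\alpha_i=\frac{H\cdot E_i}{d},\qquad \epsilon_i=1-2\alpha_i,\qquad \Lambda=2-|\alpha|^2-\frac{H^2}{d^2}.
$$
By construction and by the choice of $H$, one has $0<\epsilon_i<1$.

For $p\in\PP^1$, let $I_p\subset I$ be the set of indices of the points lying over $p$. Let $C_p\subset X$ be the strict transform of the fibre of $\F_n$ over $p$. Then
\begin{equation}\label{E:fibre}
\phi_\cc^*(p)=C_p+\sum_{i\in J_p}E_i
\end{equation}
for a subset $J_p\subset I_p$, which contains the indices of all the proper points of $\F_n$ in $I_p$.

If the fibre over $p$ is singular, let $i(p)\in I_p$ minimize $\epsilon_i$, and put $\epsilon_p=\epsilon_{i(p)}$. When $q_j$ is infinitely near to $q_i$, the divisor $E_i-E_j$ is effective and non-zero. So $q_{i(p)}$ is a proper point of $\F_n$. We write $\epsilon(T)=\sum_{p\in T}\epsilon_p$ for a set $T$ of singular values. Finally, $p_0$ denotes the singular value with
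$$\epsilon_{p_0}=\min_{i\in I}\epsilon_i .$$

\subsection{\bf An inequality of Noether--Fano type}
For $\theta\in\R^I$, we set $Q(\theta)=\sum_i\theta_i(1-\theta_i)$. The identity
\begin{equation}\label{E:square}
\epsilon\cdot\theta+|\alpha|^2=Q(\theta)+|\theta-\alpha|^2
\end{equation}
holds coordinate by coordinate. Since $H^2>0$, it gives
\begin{equation}\label{E:hodge}
Q(\theta)\geq2\quad\Longrightarrow\quad \epsilon\cdot\theta>\Lambda .
\end{equation}

\begin{lem}\label{L:num}
One has
\begin{equation}\label{E:K}
-K=\frac2d\,H+\Lambda\,\cc-\sum_i\epsilon_iE_i .
\end{equation}
Let $\cc'\ne\cc$ be a ruling. Put $e=\cc\cdot\cc'$ and $\beta_i=(\cc'\cdot E_i)/e$. Then $0\le\beta_i\le1$, and:
\begin{enumerate}
\item[(a)] $\cc'<\cc$ if and only if $\epsilon\cdot\beta<\Lambda$;
\item[(b)] $Q(\beta)=2-2/e$;
\item[(c)] if $\Sigma$ is the total transform of a section of $\F_n$ of self-intersection $-n$, then
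$$\sum_i\beta_i=n+2+\frac2e\,(\Sigma\cdot\cc'-1).$$
In particular $\sum\beta_i\equiv n \pmod 2$ when $e=1$.
\end{enumerate}
Point {\rm (c)} holds for any contraction of $X$ onto a Hirzebruch surface compatible with $\phi_\cc$.
\end{lem}

\begin{proof}
A real class $D$ with $D\cdot\cc=1$ can be written
$$2D=-\pi^*K_{\F_n}-\lambda\,\cc-2\sum\theta_iE_i,\qquad \theta_i=D\cdot E_i .$$
One computes $D^2=2-\lambda-|\theta|^2$ and $K\cdot D=\lambda-4+\sum\theta_i$. For $D=H/d$ we get $\lambda=\Lambda$, which is \eqref{E:K}. For $D=\cc'/e$, adding the two formulas gives (b).

Intersecting \eqref{E:K} with $\cc'$ gives $2-2(H\cdot\cc')/d=e(\Lambda-\epsilon\cdot\beta)$, whence (a). Intersecting $-K=2\Sigma+(n+2)\cc-\sum E_i$ with $\cc'$ gives (c). The bounds on $\beta_i$ hold because $\cc'$ is nef while $E_i$ and $\cc-E_i$ are effective.
\end{proof}

\begin{lem}\label{L:noether}
Let $\cc'<\cc$ and let $T\subset\PP^1\setminus\{p_0\}$ be such that $\cc'\cdot C_p=0$ for all $p\in T$. Then $\epsilon(T)<\Lambda$, and $T$ has at most six elements.
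\end{lem}

\begin{proof}
By \eqref{E:fibre}, one has
\begin{equation}\label{E:one}
\sum_{i\in J_p}\beta_i=1\qquad\text{for }p\in T .
\end{equation}
Hence $\epsilon(T)\le\epsilon\cdot\beta<\Lambda$. Suppose that $T$ has at least seven elements. Let $\theta$ be equal to $1/2$ at the indices $i(p)$ for $p\in T\cup\{p_0\}$, and to $0$ elsewhere. Then $Q(\theta)\ge2$. By \eqref{E:hodge} we get $\Lambda<\frac12\big(\epsilon(T)+\epsilon_{p_0}\big)\le\epsilon(T)$, a contradiction.
\end{proof}

\section{\bf The antisymmetric relations and del Pezzo surfaces}\label{S:A}

We keep the notation of \S\ref{SS:model}. Let $T$ be a set of $w\geq1$ singular values distinct from $p_0$, and put $S=T\cup\{p_0\}$. Let $Y_T$ be the blow-up of $\F_n$ at the $w+1$ proper points $q_{i(p)}$, for $p\in S$. The morphism $\pi$ factors through $Y_T$, and we identify classes on $Y_T$ with their pull-backs to $X$.

\begin{prop}\label{P:key}
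Assume that the curves $C_p$, for $p\in T$, lie in pairwise distinct fibres of a ruling $\cc'<\cc$. If $w=3$, assume also that one of the fibres of $\phi_\cc$ over $T$ has only two components. Then $Y_T$ is a del Pezzo surface of degree $7-w$, and $\cc$ is the largest of its conic fibrations.
\end{prop}

\subsection{\bf A refinement of the inequality}
Lemma \ref{L:noether} gives $w\le 6$ and $\epsilon(T)<\Lambda$. For one of the two parities of $n$ we need more.

\begin{lem}\label{L:parity}
Under the assumptions of Proposition \ref{P:key}, if $n\equiv w+1\pmod2$ then $\epsilon(S)<\Lambda$.
\end{lem}

\begin{proof}
Let $e$ and $\beta$ be attached to $\cc'$ as in Lemma \ref{L:num}. Let $\xi\geq0$ be the sum of the $\beta_i$ for $i\notin\bigcup_{p\in T}J_p$. By \eqref{E:one},
$$\sum_i\beta_i=w+\xi\qquad\text{and}\qquad \Lambda>\epsilon\cdot\beta\geq\epsilon(T)+\xi\,\epsilon_{p_0}.$$
So we are done if $\xi\geq1$.

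\smallskip\noindent\emph{The case $w=1$.} Here $n$ is even. If $e=1$, then $\xi$ is an odd integer by Lemma \ref{L:num}(c). If $e\ge2$, we use that each non-zero $\beta_i$ is at least $1/e$. This gives $2-2/e=Q(\beta)\le(1-1/e)(1+\xi)$. In both cases $\xi\geq1$.

\smallskip\noindent\emph{An inequality for $w\geq2$.} Write $T=\{p_1,\dots,p_w\}$ and set
$$t_j=1-\max_{i\in J_{p_j}}\beta_i .$$
We number the points so that $t_1\geq\dots\geq t_w$. We claim that
\begin{equation}\label{E:t}
2\,(t_3+\dots+t_w)\geq1-\xi .
\end{equation}

Since $\cc'$ is nef, each of these maxima is attained at a proper point $q_i$ of $\F_n$. For every $j\geq3$, we perform the elementary transformation centred at such a point. It replaces $E_i$ by $\cc-E_i$ and leaves the other exceptional classes unchanged. So it replaces $\beta_i=1-t_j$ by $t_j$. We obtain a contraction $X\to\F_{n'}$, where $n'\equiv n+w-2\pmod 2$ is odd. For this contraction, Lemma \ref{L:num}(c) reads
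$$2+\xi+2\,(t_3+\dots+t_w)=n'+2+\frac2e\,(\Sigma'\cdot\cc'-1).$$

The effective divisor $\Sigma'$ has connected support and meets both $C_{p_1}$ and $C_{p_2}$. If $\Sigma'\cdot\cc'$ were zero, these two curves would lie in the same fibre of $\phi_{\cc'}$. So $\Sigma'\cdot\cc'\geq1$, the right-hand side is at least $3$, and \eqref{E:t} follows.

For $w=2$, this gives $\xi\geq1$. It does so for $w=3$ as well, since the additional assumption forces $t_3=0$.

\smallskip\noindent\emph{The case $w\geq4$ and $\xi<1$.} Put
$$s_j=\frac{t_j}{2(t_3+\dots+t_w)}\quad (j\geq3),\qquad s=s_1=s_2=s_3 .$$
Then $0\le s_j\le s\le\frac12$ and $\sum_j s_j=2s+\frac12$. By \eqref{E:t}, one has $(1-\xi)s_j\le t_j$ for all $j$. If $w=4$, then $s\geq\frac14$.

When $t_j>0$, the set $I_{p_j}\setminus\{i(p_j)\}$ is not empty. Let $i_j$ be an element minimizing $\epsilon_i$ on it, and put $\eta_j=\epsilon_{i_j}\geq\epsilon_{p_j}$. When $t_j=0$, one has $s_j=0$, and the terms involving $i_j$ or $\eta_j$ below are omitted. From \eqref{E:one} we get
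$$\sum_{i\in J_{p_j}}\epsilon_i\beta_i\ \geq\ \epsilon_{p_j}+t_j(\eta_j-\epsilon_{p_j})\ \geq\ \epsilon_{p_j}+(1-\xi)s_j(\eta_j-\epsilon_{p_j}).$$
Summing over $j$ and adding $\xi\epsilon_{p_0}$, we obtain
\begin{equation}\label{E:mix}
\Lambda>\xi\,\epsilon(S)+(1-\xi)A,\qquad\text{where}\quad A=\sum_{j=1}^w\big((1-s_j)\epsilon_{p_j}+s_j\eta_j\big).
\end{equation}

Let $\theta$ be equal to $\frac12$ at the indices $i(p)$ for $p\in S$, to $s_j$ at $i_j$, and to $0$ elsewhere. As $w\geq4$, one has $\sum_j(\frac12-s_j)\geq\frac12$. Hence
$$A-\epsilon\cdot\theta=\sum_j\Big(\frac12-s_j\Big)\epsilon_{p_j}-\frac12\,\epsilon_{p_0}\geq0 .$$
Moreover
$$Q(\theta)\geq\frac{w+1}4+(1-s)\Big(2s+\frac12\Big).$$
The last term is a concave function of $s$, with values $\frac12,\frac34,\frac34$ at $s=0,\frac14,\frac12$. So $Q(\theta)\geq2$, both for $w=4$ and for $w\geq5$. By \eqref{E:hodge} we have $A>\Lambda$. Then \eqref{E:mix} gives $\xi\Lambda>\xi\,\epsilon(S)$, which proves the lemma.
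\end{proof}

\subsection{\bf Proof of Proposition \ref{P:key}}
Write $Y=Y_T$ and $E_p=E_{i(p)}$. The singular fibres of $\phi_\cc$ on $Y$ lie over $S$. Each consists of two $(-1)$-curves, of classes $E_p$ and $\cc-E_p$.

Let $D\subset Y$ be an irreducible curve with $e=D\cdot\cc>0$. Put $\theta_p=(D\cdot E_p)/e\in[0,1]$ for $p\in S$. By \eqref{E:K},
\begin{equation}\label{E:KD}
-K_Y\cdot D>e\Big(\Lambda-\sum_{p\in S}\epsilon_p\theta_p\Big).
\end{equation}
By the minimality of $\epsilon_{p_0}$ and Lemma \ref{L:noether},
\begin{equation}\label{E:far}
\sum_{p\in S}(1-\theta_p)\geq1\quad\Longrightarrow\quad\sum_{p\in S}\epsilon_p\theta_p\le\epsilon(T)<\Lambda .
\end{equation}

\smallskip\noindent\emph{Every section $D$ satisfies $D^2\geq-1$.} Here $\theta_p\in\{0,1\}$ and $-K_Y\cdot D=D^2+2$. If some $\theta_p$ vanishes, we conclude by \eqref{E:KD} and \eqref{E:far}. Otherwise $D^2\equiv n+w+1\pmod2$, since sections of $\F_n$ have self-intersection congruent to $n$. If $D^2$ is even, we conclude by \eqref{E:KD} and Lemma \ref{L:parity}. If $D^2$ is odd, we use $\epsilon(S)<\Lambda+1$. Then \eqref{E:KD} gives $D^2>-3$, hence $D^2\geq-1$.

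\smallskip\noindent\emph{The class $-K_Y$ is ample.} It is positive on the curves contained in fibres. It is also positive on a curve $D$ with $\sum(1-\theta_p)\geq1$, by \eqref{E:KD} and \eqref{E:far}.

Assume that $\sum(1-\theta_p)<1$. Contracting the curves $\cc-E_p$ gives a morphism $Y\to\F_m$, and $m\le1$ by the previous step. So $-K_{\F_m}-\cc$ is nef, and
$$-K_Y\cdot D\ \geq\ e-e\sum_{p\in S}(1-\theta_p)>0 .$$
As $K_Y^2=7-w>0$, the Nakai--Moishezon criterion shows that $Y$ is a del Pezzo surface.

\smallskip\noindent\emph{Any other conic fibration $\cc''$ of $Y$ is smaller than $\cc$.} Take for $D$ a general fibre of $\cc''$. By Lemma \ref{L:num}(a), we must show that $\sum\epsilon_p\theta_p<\Lambda$. By \eqref{E:far} we may assume that $\sum(1-\theta_p)<1$. Then $Q(\theta)<1$, so $e=1$ by Lemma \ref{L:num}(b). It follows that all the $\theta_p$ equal $1$, and that $n\equiv w+1\pmod 2$ by Lemma \ref{L:num}(c). We conclude by Lemma \ref{L:parity}.\qed

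\subsection{\bf Proof of Theorem \ref{T:A}}
Let $\omega$ be a non-zero antisymmetric relation of weight $w$, with leading ruling $\cc$. For $p\ne p_0$, let $\zeta_p\in\HH_\cc$ be the pull-back of the form whose only poles are $p$ and $p_0$, with residues $1$ and $-1$. These forms are a basis of $\HH_\cc$. So we can write
$$\omega_\cc=\sum_Ta_T\bigwedge_{p\in T}\zeta_p ,$$
where $T$ runs through the $w$-element subsets of $\PP^1\setminus\{p_0\}$, each with a fixed order.

If $a_T\neq0$ and $T=\{p_1,\dots,p_w\}$, then $\omega_\cc(p_1,\dots,p_w)\neq0$. By Lemma \ref{L:res}, the curves $C_p$ for $p\in T$ lie in distinct fibres of a ruling $\cc'<\cc$. Lemma \ref{L:noether} gives $w\le6$, which is the first point.

Under the assumptions of the second or third point, Proposition \ref{P:key} applies to every $T$ with $a_T\neq0$. The pull-back of ${\bf HLog}_{Y_T}$ has leading ruling $\cc$, and its $\cc$-component is $\pm\bigwedge_{p\in T}\zeta_p$. So for suitable signs, the relation
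$$\omega-\sum_T\pm\,a_T\,{\bf HLog}_{Y_T}$$
involves only rulings smaller than $\cc$. There are finitely many of these, and we conclude by induction.\qed

\begin{rem}
Under the same assumptions, the proof gives a basis of the antisymmetric relations. It consists of the ${\bf HLog}_{Y_T}$, for the pairs $(\cc,T)$ such that $Y_T$ is a del Pezzo surface whose largest conic fibration is $\cc$. Indeed, their leading components are linearly independent.
\end{rem}

\section{\bf Relations of arbitrary symmetry type}\label{S:B}

For a general symbol, the points $p_j$ of Lemma \ref{L:res} need not be distinct. If a point occurs $k$ times, we may prescribe $k$ components of its fibre. We will show that a bounded number of well-chosen components is enough, however complicated the fibre is.

\subsection{\bf A function on the components of a fibre}
We keep the notation of \S\ref{SS:model}. Let $v$ be a component of the fibre over $p$. Let $b(v)$ be its multiplicity in the fibre and $m_i(v)$ its multiplicity in $E_i$. We set
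$$\psi(v)=\sum_{i\in I_p}\Big(\epsilon_i\,\frac{m_i(v)}{b(v)}+\alpha_i^2\Big)\geq0 .$$

\begin{lem}\label{L:psi}
For every ruling $\cc'<\cc$, one has
$$\sum_{p}\min\big\{\psi(v)\ \big|\ v\subset\phi_\cc^{-1}(p),\ \cc'\cdot v>0\big\}<2 .$$
\end{lem}

\begin{proof}
The numbers $\nu(v)=b(v)(\cc'\cdot v)/e$ are non-negative, and they add up to $1$ on each fibre. One has $\beta_i=\sum_v\nu(v)m_i(v)/b(v)$. Summing over the components of all singular fibres and using Lemma \ref{L:num}(a), we get
$$\sum_v\nu(v)\psi(v)=\epsilon\cdot\beta+|\alpha|^2<\Lambda+|\alpha|^2<2 .\qedhere$$
\end{proof}

\begin{prop}\label{P:count}
For each integer $k$ with $1\le k\le11$, a fibre has at most $k$ components $v$ with $\psi(v)<(k+3)/16$.
\end{prop}

The proof occupies the next two subsections.

\subsection{\bf Blocks}
Fix a singular fibre, over $p$. Its components are $C_p$ and the strict transforms $v_i$ of the exceptional curves of the $q_i$, for $i\in I_p$.

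Assume that $b(v_j)=1$. When it is blown up, $q_j$ lies on a single component $u$ of the fibre, and $b(u)=1$. Blowing it up creates a node $u\cap v_j$. The \emph{block} $B$ of $j$ consists of $j$ and of the indices of the points equal or infinitely near to this node.

The blocks form a partition of $I_p$. Indeed, all the components above the node have multiplicity at least $2$. Blowing up any other point of $v_j$ gives a component of multiplicity $1$, which starts a new block.

Fix a block $B$ and let $(\mathbf e_i)$ be the canonical basis of $\R^B$. For $v=u$ or $v=v_l$ with $l\in B$, we set
$$\gamma(v)=\Big(\frac{m_i(v)}{b(v)}\Big)_{i\in B}\in\R^B .$$
Thus $\gamma(u)=0$ and $\gamma(v_j)=\mathbf e_j$. For the other $l\in B$, one has
\begin{equation}\label{E:rec}
b(v_l)=\sum b(v'),\qquad b(v_l)\,\gamma(v_l)=\mathbf e_l+\sum b(v')\,\gamma(v'),
\end{equation}
where the sums are over the one or two components $v'$ through $q_l$. By induction, the coordinates of $\gamma(v_l)$ add up to at least $1$, for every $l\in B$.

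We put $R(\gamma)=1-Q(\gamma)$. This function satisfies
\begin{equation}\label{E:convex}
R\big(t\gamma+(1-t)\gamma'\big)=tR(\gamma)+(1-t)R(\gamma')-t(1-t)\,|\gamma-\gamma'|^2 .
\end{equation}

\begin{lem}\label{L:block}
Choose $N\geq1$ distinct indices $l\in B$. The convex hull of the corresponding vectors $\gamma(v_l)$ contains a point $\gamma$ with
$$R(\gamma)\le\max\Big(\frac18,\frac{4}{3N}\Big).$$
\end{lem}

\begin{proof}
The dual graph of $u$ and the $v_l$, for $l\in B$, is a tree. It is built from the edge $uv_j$ by two operations. Blowing up a node subdivides an edge. Blowing up another point attaches a leaf, to a vertex of multiplicity at least $2$.

\smallskip\noindent\emph{Distances.} To an edge $v'v''$ with multiplicities $b',b''$, we attach the vector $\mathbf f=\gamma(v'')-\gamma(v')$. We claim that these vectors are pairwise orthogonal and that $|\mathbf f|^2=1/(b'b'')$. This follows by induction from \eqref{E:rec}. A new leaf adds the vector $\mathbf e_l/b'$, and a subdivision replaces $\mathbf f$ by
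$$\frac{b''\mathbf f+\mathbf e_l}{b'+b''}\qquad\text{and}\qquad\frac{b'\mathbf f-\mathbf e_l}{b'+b''}.$$
Hence $\delta(v,v')=|\gamma(v)-\gamma(v')|^2$ is the distance in the tree, when edges have length $1/(b'b'')$.

\smallskip\noindent\emph{Values of $R$.} Put $\kappa(v)=b(v)R(\gamma(v))$, so that $\kappa(u)=\kappa(v_j)=1$. By \eqref{E:rec} and \eqref{E:convex},
$$\kappa(v_l)=\kappa(v')+\kappa(v'')-1\quad\text{(subdivision)},\qquad \kappa(v_l)=\kappa(v')-1+\frac1{b(v')}\quad\text{(leaf)}.$$

On the chain joining $u$ to $v_j$, we thus have $\kappa=1$, that is $R=1/b$. Label each vertex of this chain by the $j$-th coordinate of $\gamma$. The labels are obtained from $\frac01$ and $\frac11$ by taking successive mediants. So they are distinct reduced fractions with denominator $b$, and $\delta$ is the usual distance between them.

Off the chain one has $\kappa\le\frac12$. A vertex created as a leaf on a vertex of the chain of multiplicity $b$ has $R=1/b^2$. Every other vertex off the chain has $\kappa\le0$ or $b\geq4$, hence $R\le\frac18$.

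Consequently, if $R(\gamma(v_l))>\frac18$, then $R(\gamma(v_l))=1/\ell$ for some $\ell\in\{1,\dots,7\}$. We call $\ell$ the level of $v_l$. The vertices of level $\ell$ lie on the chain and are labelled by reduced fractions $a/\ell\in(0,1]$. The only exceptions are the vertices created as leaves on the vertex $\frac12$. They have level $4$, and lie on distinct branches at distance $\frac14$ from that vertex.

\smallskip\noindent\emph{Counting.} We may assume that $R>\frac18$ on the whole convex hull. The midpoint of two vertices of level $\ell$ at distance $\delta$ has $R=1/\ell-\delta/4$. This rules out the following pairs among the chosen vertices:
$$
\begin{array}{c|cccc}
\text{level }\ell&4&5&6&7\\ \hline
\text{distance at least}&1/2&2/5&2/3&1/7\\
R\text{ at most}&1/8&1/10&0&3/28
\end{array}
$$
So there is at most one chosen vertex in each of the levels $1,2,4,6,7$, and there are at most two in each of the levels $3$ and $5$.

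Let $\ell$ be the largest level which occurs. Then $N\le\ell$ for $\ell\le2$, $N\le\ell+1$ for $\ell=3,4$, and $N\le\ell+2$ for $\ell\geq5$. It follows that $1/\ell\le4/(3N)$, unless $\ell=5$ and $N=7$. In that case there are two vertices of level $5$, and their midpoint has $R\le\frac3{20}<\frac4{21}$.
\end{proof}

\subsection{\bf Proof of Proposition \ref{P:count}}
We may assume that the fibre is singular. If $v\neq C_p$, then $\sum_{i\in J_p}m_i(v)=b(v)$ by \eqref{E:fibre}. Hence
$$\psi(v)\geq\epsilon_p+\alpha_{i(p)}^2=(1-\alpha_{i(p)})^2\geq\frac14 .$$
This settles the case $k=1$.

Let $2\le k\le11$ and put $r=(13-k)/16\geq\frac18$. Let $N$ be the number of components $v_l$ with $\psi(v_l)<1-r$. It suffices to prove that $N<k$, and we may assume that $N\geq1$. For each block $B$ containing $N_B\geq1$ of these components, let $\gamma_B$ be the point given by Lemma \ref{L:block}.

Take weights $\lambda_B\geq0$ with sum $1$, and put $\theta=\sum\lambda_B\gamma_B\in\R^{I_p}$. This is a convex combination of the vectors $\gamma(v_l)$ of our $N$ components. Each $\gamma(v_l)$ is obtained from $(m_i(v_l)/b(v_l))_{i\in I_p}$ by setting some coordinates to zero, and the $\epsilon_i$ are positive. So \eqref{E:square} gives
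$$Q(\theta)\le\sum_{i\in I_p}(\epsilon_i\theta_i+\alpha_i^2)<1-r .$$
On the other hand, the blocks are disjoint and the coordinates of $\gamma_B$ add up to at least $1$. Therefore
$$Q(\theta)\geq\sum_B\Big(\lambda_B(1-\lambda_B)+\lambda_B^2\,Q(\gamma_B)\Big)=1-\sum_B\lambda_B^2\,R(\gamma_B).$$

We obtain $r<\sum\lambda_B^2R(\gamma_B)$ for all weights. Putting all the weight on one block shows that $R(\gamma_B)>\frac18$. So $R(\gamma_B)\le4/(3N_B)$ for every $B$. Taking now $\lambda_B=N_B/N$, we get $r<4/(3N)$. Since $k(13-k)\geq22$, this gives
$$N<\frac{64}{3(13-k)}<k .$$
The proposition is proved.\qed

\subsection{\bf Proof of Theorem \ref{T:B}}
We will use the following consequence of the residue theorem. Fix some of the variables of the function $\omega_\cc(p_1,\dots,p_w)$, in such a way that it is not identically zero in the others. Then any further variable can be given \emph{at least two} values for which this remains true. So we can always avoid one prescribed value.

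\smallskip\noindent\emph{First point.} Let $w\geq23$ and assume that some symbol in the relation is not symmetric. It is then not fixed by some transposition $\tau$. Replacing $\omega$ by $\omega-\tau\omega$ and permuting the factors, we get a non-zero relation which is antisymmetric in the factors $22$ and $23$. Let $\cc$ be its leading ruling.

We claim that there are points with $\omega_\cc(p_1,\dots,p_w)\neq0$ such that no point occurs more than $11$ times among $p_1,\dots,p_{23}$. First fix $p_{24},\dots,p_w$ so that the function does not vanish identically. Then choose $p_1,\dots,p_{21}$ one after the other. At each stage at most one point has already occurred $11$ times, and we avoid it.

We are left with a non-zero antisymmetric function $f(p_{22},p_{23})$, and at most one point $z$ to avoid. If $f$ vanished on all pairs not containing $z$, it would vanish identically, because its sum over each variable is zero. So we can choose $p_{22}$ and $p_{23}$ different from $z$. They are distinct by antisymmetry, and the claim follows.

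Let $k_p$ be the number of occurrences of $p$ among $p_1,\dots,p_{23}$. At least three of the $k_p$ are positive. By Proposition \ref{P:count}, we can choose the curves $v_j$ of Lemma \ref{L:res} so that, for each $p$ with $k_p>0$, they include all the components over $p$ with $\psi<(k_p+3)/16$. That lemma gives a ruling $\cc'<\cc$ with $\cc'\cdot v_j=0$ for all $j$. By Lemma \ref{L:psi},
$$2>\sum_{k_p>0}\frac{k_p+3}{16}\geq\frac{23+3\cdot3}{16}=2,$$
which is absurd.

\smallskip\noindent\emph{Second point.} Assume that the relation is not zero, and let $\cc$ be its leading ruling. Choose $p_1,\dots,p_w$, all different from $p_0$, with $\omega_\cc(p_1,\dots,p_w)\neq0$. If two of them were equal, the curves $v_j$ of Lemma \ref{L:res} could be chosen to include a whole fibre, which is impossible. So they are distinct. Applying Lemma \ref{L:res} to the curves $C_{p_j}$, and then Lemma \ref{L:noether}, we get $w\le6$.\qed

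\subsection{\bf Proof of Corollary \ref{C:Li}}
Let $X$ be a blow-up of $\PP^2$ on which the $U_i$ are morphisms. They factor through pairwise distinct rulings $\cc_i$. The forms $a_i=d\Log U_i$ and $a_i'=d\Log(1-U_i)$ are linearly independent elements of $\HH_{\cc_i}$. The part of weight $w$ of the assumed identity says that $\sum c_i\,a_i^{\otimes(w-1)}\otimes a'_i$ is a sum of shuffle products of tensors of positive weight.

Define $\rho$ by $\rho(h)=h$ for $h\in\HH$, and by
$$\rho(h_1\otimes\dots\otimes h_k)=\rho(h_1\otimes\dots\otimes h_{k-1})\otimes h_k-\rho(h_2\otimes\dots\otimes h_k)\otimes h_1 .$$
This operator is the transpose of the iterated Lie bracket, so it kills shuffle products \cite{Re}. Applying it gives
$$\sum_ic_i\,(a_i\otimes a'_i-a'_i\otimes a_i)\otimes a_i^{\otimes(w-2)}=0 .$$
This is a relation of weight $w$ on $X$. By Theorem \ref{T:B} each of its terms is symmetric. Each is also antisymmetric in the first two factors, so $c_i=0$ for all $i$.\qed

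\section{\bf Perspectives and questions}

\subsection{\bf Weight three in special position}
The additional assumption in weight $3$ is used only to obtain $\xi\geq1$ in Lemma \ref{L:parity}. That inequality can fail without it. Blow up $\PP^1\times\PP^1$ at two general points on each of three fibres of a ruling $\cc$. The image $-2K-\cc$ of $\cc$ under the Geiser involution sends the three $(-2)$-curves to distinct points, and it has $\xi=0$. We do not know whether such pairs of rulings lead to new identities.

\subsection{\bf The optimal weight}
Consider the largest weight of a relation on a rational surface whose terms are not all polynomials in logarithms. By \cite{CP} and Theorem \ref{T:B}, it lies between $6$ and $22$.

\begin{question}
Is it equal to $6$? For classical polylogarithms on webs of rational curves, is Kummer's weight $5$ the largest possible?
\end{question}

\subsection{\bf Leaves of positive genus}
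The rationality of the leaves enters through the equality $K\cdot\cc=-2$, which is used throughout. Our results therefore do not decide whether $\Li_w$ has non-trivial functional equations for all $w$. They show that for $w\geq23$, an equation in two variables with pairwise independent rational arguments must involve a pencil of curves of positive genus.

\begin{thebibliography}{HM}

\bibitem[CP]{CP} A.-M. Castravet, L. Pirio. \emph{Hyperlogarithmic functional equations on del Pezzo surfaces}. Adv. Math. {\bf 442} (2024), 109567; arXiv:2301.06775.

\bibitem[Ch]{Ch} K.-T. Chen. \emph{Iterated path integrals}. Bull. Amer. Math. Soc. {\bf 83} (1977), 831--879.

\bibitem[Co]{Co} A. Corti. \emph{Factoring birational maps of threefolds after Sarkisov}. J. Algebraic Geom. {\bf 4} (1995), 223--254.

\bibitem[dJ]{dJ} R. de Jeu. \emph{Describing all multivariable functional equations of dilogarithms}. Preprint (2020).

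\bibitem[FP]{FP} G. Fazoli, J. V. Pereira. \emph{Abelian relations are Liouvillian}. Preprint arXiv:2609.21007 (2026).

\bibitem[Ga]{Ga} H. Gangl. \emph{Functional equations for higher logarithms}. Selecta Math. {\bf 9} (2003), 361--377.

\bibitem[Gr]{Gr} P. Griffiths. \emph{The legacy of Abel in algebraic geometry}. In: The legacy of Niels Henrik Abel, Springer (2004).

\bibitem[HM]{HM} R. Hain, R. MacPherson. \emph{Higher logarithms}. Illinois J. Math. {\bf 34} (1990), 392--475.

\bibitem[Ka]{Ka} A.-S. Kaloghiros. \emph{Relations in the Sarkisov program}. Compos. Math. {\bf 149} (2013); arXiv:1203.3767.

\bibitem[LZ]{LZ} S. Lamy, S. Zimmermann. \emph{Signature morphisms from the Cremona group over a non-closed field}. J. Eur. Math. Soc. {\bf 22} (2020); arXiv:1707.07955.

\bibitem[Le]{Le} L. Lewin. \emph{Polylogarithms and associated functions}. North-Holland (1981).

\bibitem[P]{P} L. Pirio. \emph{A story of webs: the webs by conics on del Pezzo quartic surfaces and Gelfand-MacPherson's web of the spinor tenfold}. Preprint arXiv:2507.12180 (2025).

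\bibitem[Re]{Re} R. Ree. \emph{Lie elements and an algebra associated with shuffles}. Ann. of Math. {\bf 68} (1958), 210--220.

\bibitem[We]{We} G. Wechsung. \emph{\"Uber die Unm\"oglichkeit des Vorkommens von Funktionalgleichungen gewisser Struktur f\"ur Polylogarithmen}. Aequationes Math. {\bf 5} (1970).

\end{thebibliography}

\end{document}
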